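\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\JJ}{\mathbb J}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Strong Convergence and Large Deviations for Convex Multi-Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study polynomials in several interacting random matrices with a uniformly convex potential, without any restriction on the strength of the interaction. We show that such polynomials have no outliers, so that the matrices converge strongly. For polynomial potentials, we also prove large deviation principles for the spectrum, the largest eigenvalue and the weighted spectral measure, and we obtain a sum rule of Killip--Simon type. Our main tools are two tridiagonal representations for tuples of matrices.
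\end{abstract}

\section{Introduction}

Multi-matrix models describe several random matrices which interact through a common potential. Let $\HH_n$ be the space of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices of size $n$. Given a self-adjoint polynomial $V$ in $d$ noncommuting variables, the model is the random tuple $X^{(n)}\in\HH_n^d$ with density
\begin{align}\label{eq:model}
\frac1{Z_n}\exp\Big(-\frac{n\beta}2\Tr V(X_1,\dots,X_d)\Big).
\end{align}
For $V=\frac12\sum_i x_i^2$, the matrices are independent and belong to the Gaussian orthogonal or unitary ensemble. Other potentials arise in the enumeration of colored maps and in free probability \cite{GM06,GS09,Jek20}. For $d\geq2$ there is in general no formula for the law of the eigenvalues, and a standard assumption is that $\Tr V$ is uniformly convex. An example is
\begin{align*}
V=\frac12\sum_{i=1}^d x_i^2+t\Big(\sum_{i=1}^d x_i^2\Big)^2
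\end{align*}
with any $t\geq0$, because $\Tr(\sum_iX_i^2)^2$ is the fourth power of a Schatten norm.

We consider two questions about the eigenvalues of a polynomial $P(X^{(n)})$. The first is whether all of them approach the support of the limiting eigenvalue distribution. If this holds for every self-adjoint $P$, the tuple is said to converge \emph{strongly}. Strong convergence was discovered by Haagerup and Thorbj{\o}rnsen \cite{HT05} for the Gaussian unitary ensemble and extended to other independent matrices in \cite{Sch05,And13,CM14}. For interacting matrices, Guionnet and Shlyakhtenko \cite{GS09} proved it when the gradient of $V$ is monotone in the sense of an operator inequality. Convexity only provides the trace of that inequality. More recently, \cite{JNP26} obtained strong convergence from an asymptotic expansion of transport maps, under quantitative bounds on the second derivative of the potential. As far as we know, the case of a general uniformly convex potential has remained open.

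The second question is how unlikely an outlier is. For one Gaussian matrix, the large deviation principle (LDP) for the largest eigenvalue is due to \cite{BDG01}. Results for several matrices are recent. Austin \cite{Aus25} treated polynomials in independent Haar unitary matrices. Guionnet, Husson and Reker treated Gaussian Kronecker matrices \cite{GHR25}, and then the spectrum of any self-adjoint polynomial in independent Gaussian matrices \cite{GHR26}. These works do not cover interacting models.

We answer both questions for all uniformly convex models. Strong convergence (Theorem \ref{thm:strong}) holds in fact for every invariant, uniformly log-concave ensemble with convergent moments, and no smoothness of the potential is needed. It follows from an estimate at fixed $n$ which rules out small isolated groups of eigenvalues (Theorem \ref{thm:isolated}). For polynomial potentials, we prove an LDP with an explicit rate function for the Jacobi coefficients of the tuple (Theorem \ref{thm:LDPJ}). From these two results we derive the LDP for the spectrum (Theorem \ref{thm:LDPS}) and a sum rule for the weighted spectral measure (Theorem \ref{thm:sumrule}).

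Our starting point is the method which G\"otz and Nagel \cite{GN25} use for the Laguerre ensemble, and which goes back to \cite{GR11,GNR16}. One proves an LDP for the entries of the tridiagonal model of \cite{DE02} and carries it over to spectral quantities. For interacting matrices the entries are no longer independent, but their law is log-concave, and this is a sufficient substitute. The spectrum is not a continuous function of the entries, and strong convergence is what allows us to make the transfer nevertheless.

We state the theorems in Section \ref{sec:results}, set up the tridiagonal representations in Section \ref{sec:tri}, and give the proofs in Section \ref{sec:proofs}.

\section{Results}\label{sec:results}

Let $\FF=\RR$ if $\beta=1$ and $\FF=\CC$ if $\beta=2$, let $\mathbb U_n$ be the orthogonal or unitary group of $\FF^n$, and set $a_n=n\beta/2$. We write $\tr=\frac1n\Tr$. For a matrix or a tuple of matrices we use the norms
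\begin{align*}
\|X\|=\max_i\|X_i\|_{\mathrm{op}},\qquad \|X\|_{\HS}^2=\sum_i\Tr X_i^*X_i,\qquad |X|^2=\sum_i\tr X_i^*X_i .
\end{align*}
The group $\mathbb U_n$ acts on tuples by simultaneous conjugation. A map $H$ on $\HH_n^d$ with values in matrices or tuples is \emph{equivariant} if $H(QXQ^*)=QH(X)Q^*$ for all $Q\in\mathbb U_n$.

We call $(X^{(n)})_n$ a \emph{convex ensemble} if $X^{(n)}$ has a density proportional to $\exp(-a_nU_n)$, where $U_n:\HH_n^d\to(-\infty,\infty]$ is invariant under conjugation and
\begin{align}\label{eq:convex}
X\mapsto U_n(X)-\frac\kappa2\|X\|_{\HS}^2\quad\text{is convex}
\end{align}
for some $\kappa>0$ independent of $n$. If moreover $U_n=\Tr V$ for a self-adjoint polynomial $V$ with coefficients in $\FF$, we speak of a \emph{convex matrix model}. The letter $Y$ always denotes a Gaussian tuple, which corresponds to $U_n(X)=\frac12\|X\|_\HS^2$.

\subsection{Strong Convergence for Convex Ensembles}

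We denote the spectrum by $\spec$ and the Hausdorff distance of nonempty compact subsets of $\RR$ by $d_H$.

\begin{thm}\label{thm:strong}
Let $(X^{(n)})_n$ be a convex ensemble such that
\begin{align}\label{eq:tau}
\tau(P)=\lim_{n\to\infty}\EE\tr P(X^{(n)})
\end{align}
exists in $\CC$ for every polynomial $P$. Every convex matrix model has this property. Then for every self-adjoint polynomial $P$, the numbers $\tau(P^k)$ are the moments of a compactly supported probability measure $\mu_P$, and
\begin{align*}
d_H\big(\spec P(X^{(n)}),\,\supp\mu_P\big)\xrightarrow[n\to\infty]{}0\qquad\text{almost surely.}
\end{align*}
In particular, $\|P(X^{(n)})\|\to\lim_{k\to\infty}\tau((P^*P)^k)^{1/2k}$ almost surely for every polynomial $P$.
\end{thm}

The dimension may run through a subsequence. Since $U_n$ can be infinite, the theorem also applies to models conditioned on an invariant convex set, such as an operator norm ball. It contains the Gaussian theorems of \cite{HT05,Sch05}, which we do not use. The main step is the following statement, which involves no limiting object.

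\begin{thm}\label{thm:isolated}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\geq n_0$, and let $H$ be an equivariant map from $\HH_n^d$ to the complex Hermitian $n\times n$ matrices which is $1$-Lipschitz for $\|\cdot\|_\HS$. Let $x\in\RR$ and $0<\delta\leq1$. If the expected number of eigenvalues of $H(Y)$ in $[x-2\delta,x+2\delta]$ is at most $c\delta^6n$, then the expected number in $[x-\delta,x+\delta]$ is at most $n\exp(-c\delta n^{1/12})$.
\end{thm}

We have not tried to optimize the exponents $6$ and $1/12$.

\subsection{Large Deviations for the Jacobi Coefficients}

Recall that random elements $Z_n$ of a metric space satisfy an LDP with speed $a_n$ and good rate function $I$ if $I\geq 0$ has compact level sets and, for all Borel sets $B$,
\begin{align*}
-\inf_{B^\circ}I\leq\liminf_{n\to\infty}\frac1{a_n}\log\PP(Z_n\in B)\leq\limsup_{n\to\infty}\frac1{a_n}\log\PP(Z_n\in B)\leq-\inf_{\overline B}I .
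\end{align*}
For the rest of Section \ref{sec:results}, $(X^{(n)})_n$ is a convex matrix model with potential $V$.

Put $\nu(i,j)=d(j-1)+i+1$ for $1\leq i\leq d$ and $j\geq1$. This is a bijection onto $\{2,3,\dots\}$ with $\nu(i,j)>j$. A \emph{Jacobi tuple} is a tuple $J=(J_1,\dots,J_d)$ of bounded self-adjoint matrices over $\FF$, of finite or infinite size, such that
\begin{align}\label{eq:pattern}
(J_i)_{k,j}=0\quad\text{for }k>\nu(i,j),\qquad c_{\nu(i,j)}(J):=(J_i)_{\nu(i,j),j}\geq0 .
\end{align}
For $d=1$ this is a Jacobi matrix. In general, each $J_i$ is block tridiagonal with blocks of sizes $1,d,d^2,\dots$. Let $\JJ$ be the space of infinite Jacobi tuples with the topology of entrywise convergence. Finite tuples are embedded in $\JJ$ by adding zeros, but their spectra always refer to the finite matrices.

We will see in Lemma \ref{lem:model} that a change of basis fixing the first unit vector $e_1$ turns $X^{(n)}$ into a Jacobi tuple $J^{(n)}$.

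\begin{thm}\label{thm:LDPJ}
The tuples $J^{(n)}$ converge in probability to a deterministic $J^V\in\JJ$. It satisfies $\inf_kc_k(J^V)>0$ and $\langle e_1,P(J^V)e_1\rangle=\tau(P)$ for all polynomials $P$. Moreover, $(J^{(n)})_n$ satisfies an LDP in $\JJ$ with speed $n\beta/2$ and a good rate function $\mathcal I$. If $K=J-J^V$ is Hilbert--Schmidt and $c_k(J)>0$ for all $k$, then
\begin{align}\label{eq:rate}
\mathcal I(J)=\Tr\Big[V(J)-V(J^V)-\frac{d}{dt}V(J^V+tK)\Big|_{t=0}\Big]+2\sum_{k\geq2}g\Big(\frac{c_k(J)}{c_k(J^V)}\Big),
\end{align}
where $g(u)=u-1-\log u$. Otherwise $\mathcal I(J)=\infty$. In all cases, $\mathcal I(J)\geq\frac\kappa2\|J-J^V\|_\HS^2$.
\end{thm}

Every term in the square bracket contains at least two factors from $K$, so the trace is well defined. In the Gaussian case with $d=1$, the limit $J^V$ is the free Jacobi matrix, and \eqref{eq:rate} becomes
\[
\frac12\sum_k J_{k,k}^2+\sum_k(c_k^2-1-\log c_k^2).
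\]
This is the rate function for the coefficients in \cite{GR11,GN25}. For one matrix with a polynomial potential, see \cite{GNR22}.

\subsection{Large Deviations for the Spectrum}

Fix a self-adjoint polynomial $P$ with coefficients in $\FF$, and let $S_n=\spec P(X^{(n)})$.

\begin{thm}\label{thm:LDPS}
The sequence $(S_n)_n$ satisfies an LDP for the distance $d_H$ with speed $n\beta/2$ and good rate function
\begin{align*}
\mathcal F(S)=\inf\{\mathcal I(J): J\in\JJ,\ \spec P(J)=S\}.
\end{align*}
It vanishes only at $S=\supp\mu_P$, and it is infinite unless $S\supset\supp\mu_P$.
\end{thm}

By the contraction principle, the largest eigenvalue of $P(X^{(n)})$ satisfies an LDP with good rate function
\[
x\mapsto\inf\{\mathcal I(J):\max\spec P(J)=x\},
\]
and the analogous statement holds for the norm. For independent Gaussian matrices, an LDP for these quantities was proved in \cite{GHR26}.

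\subsection{On a sum rule for the spectral measure}

Let $\mu_n$ be the weighted spectral measure of $P(X^{(n)})$, whose $k$-th moment is $\langle e_1,P(X^{(n)})^ke_1\rangle$. For a Jacobi tuple $J$, define $\mu_{P,J}$ in the same way from $P(J)$. We write $\mathcal K(\nu|\mu)$ for the relative entropy of $\nu$ with respect to $\mu$.

\begin{thm}\label{thm:sumrule}
In the space of compactly supported probability measures with the weak topology, $(\mu_n)_n$ satisfies an LDP with speed $n\beta/2$. Its good rate function is given by either side of the identity
\begin{align}\label{eq:sumrule}
\inf\{\mathcal I(J):\mu_{P,J}=\mu\}=\mathcal K(\mu_P|\mu)+\inf\{\mathcal F(S):S\supset\supp\mu\}.
\end{align}
\end{thm}

This has the structure of the sum rule of Killip and Simon \cite{KS03}: a cost for the coefficients equals a reversed relative entropy plus a cost for the outliers. The derivation of such identities from large deviations is due to \cite{GNR16}. A related formula for independent Haar unitary matrices is the three-entropy formula of \cite{Aus25}.

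\section{Tridiagonal representations}\label{sec:tri}

\subsection{Jacobi tuples and spectral measures}\label{sec:jacobi}

By \eqref{eq:pattern}, the vector $P(J)e_k$ is supported in a finite set depending only on $P$ and $k$, and it is a continuous function of finitely many entries of $J$. Hence the moments of $\mu_{P,J}$ are continuous on $\JJ$. Since these measures have compact support, $J\mapsto\mu_{P,J}$ is weakly continuous. The sets $\{J\in\JJ:\|J\|\leq t\}$ are compact.

If all $c_k(J)$ are positive, then $J$ is determined by the numbers $\langle e_1,P(J)e_1\rangle$, where $P$ ranges over all polynomials. Indeed, for $k=\nu(i,j)$ we have
\begin{align*}
c_ke_k=J_ie_j-\sum_{l<k}\langle e_l,J_ie_j\rangle e_l .
\end{align*}
By induction, $e_k=q_k(J)e_1$ for a polynomial $q_k$ computed from these numbers.

Finally, let $J_m\to J$ in $\JJ$, where the $J_m$ have bounded norms and finite sizes tending to infinity. Polynomial approximation gives $f(P(J_m))e_k\to f(P(J))e_k$ for self-adjoint $P$, continuous $f$ and every $k$. Taking $f$ supported near a given point, we see that
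\begin{align}\label{eq:semicont}
\operatorname{dist}\big(x,\spec P(J_m)\big)\to0\qquad\text{for every }x\in\spec P(J).
\end{align}

\subsection{Random Jacobi tuples}

The next lemma extends the construction of \cite{Tro84,DE02} to several matrices. A unitary counterpart for independent Haar matrices appears in \cite{Aus25}.

\begin{lem}\label{lem:model}
For a convex ensemble, there is a random $Q\in\mathbb U_n$ with $Qe_1=e_1$ such that $J^{(n)}=QX^{(n)}Q^*$ is a Jacobi tuple. On the convex cone of Jacobi tuples of size $n$, it has a Lebesgue density proportional to
\begin{align}\label{eq:density}
\exp\big(-a_nU_n(J)\big)\prod_{k=2}^nc_k(J)^{\beta(n-k+1)-1}.
\end{align}
\end{lem}

\begin{proof}
For $k=2,\dots,n$ in turn, write $k=\nu(i,j)$ and let $z$ be the part of column $j$ of the $i$-th matrix in rows $k,\dots,n$. Choose an isometry of these coordinates, depending only on $z$, which maps $z$ to $\|z\|e_k$. Conjugate the whole tuple by it. The columns treated earlier have index less than $k$ and vanish in rows $k,\dots,n$, so they do not change. The result is a Jacobi tuple.

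Suppose the tuple is Gaussian. After step $k$, the entries outside the treated columns and their transposes form a lower right principal submatrix of each matrix, which contains the indices $k,\dots,n$. By induction, these submatrices were Gaussian and independent of $z$ and of the other treated entries before the conjugation. They remain so afterwards, by invariance. Hence the entries of the final tuple on and below the diagonal are independent, $n\beta c_k^2$ is $\chi^2_{\beta(n-k+1)}$-distributed, and the other entries not forced to vanish have their original Gaussian laws. This is \eqref{eq:density} for $U_n=\frac12\|\cdot\|_\HS^2$.

In general, the density of $X^{(n)}$ with respect to the Gaussian law is invariant under conjugation. It therefore takes the same value at $X^{(n)}$ and at $J^{(n)}$, which gives \eqref{eq:density}.
\end{proof}

The exponents in \eqref{eq:density} are nonnegative. Thus the potential of $J^{(n)}$ again satisfies \eqref{eq:convex}. For one matrix, this log-concavity was exploited in \cite{KRV16}.

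\subsection{The Jacobi operator of a Gaussian tuple}

Our second representation acts on functions of $Y$. Let $(E_\alpha)$ be an orthonormal basis of $\HH_n$ for $\|\cdot\|_\HS$, and write
\[
Y_i=\sigma\sum_\alpha\xi_{i\alpha}E_\alpha,\qquad \sigma^2=\frac1{a_n}\leq\frac2n,
\]
with independent standard normal $\xi_{i\alpha}$. The derivative $\partial_{i\alpha}=\partial/\partial\xi_{i\alpha}$ has the adjoint $\partial_{i\alpha}^*=\xi_{i\alpha}-\partial_{i\alpha}$. For a complex matrix $M$, the sum $\sum_\alpha E_\alpha ME_\alpha$ equals $(\Tr M)I$ if $\beta=2$ and $\frac12((\Tr M)I+M^\top)$ if $\beta=1$. In both cases,
\begin{align}\label{eq:casimir}
\sum_\alpha E_\alpha ME_\alpha\leq(\Tr M)I\qquad\text{for }M\geq0 .
\end{align}

Let $\mathcal E$ be the Hilbert space of square integrable equivariant maps $h:\HH_n^d\to\CC^{n\times n}$, with inner product $\langle h,h'\rangle=\EE\tr h(Y)^*h'(Y)$ and norm $\|\cdot\|_2$. Let $\mathcal E_\ell$ consist of those $h\in\mathcal E$ whose entries are polynomials in $\xi$ of degree at most $\ell$, with $\mathcal E_{-1}=\{0\}$. Conjugation acts orthogonally on $\xi$, so the terms $h_k$ of degree $k$ in the Hermite expansion of $h\in\mathcal E$ are again equivariant. If $h$ is a polynomial or Lipschitz, then
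\begin{align}\label{eq:dirichlet}
\EE|\nabla h|^2=\sum_{k\geq0}k\|h_k\|_2^2,\qquad\text{where }|\nabla h|^2=\sum_{i,\alpha}|\partial_{i\alpha}h|^2 .
\end{align}
Define
\begin{align*}
A_ih=\sigma\sum_\alpha E_\alpha\,\partial_{i\alpha}h,\qquad A_i^*h=\sigma\sum_\alpha E_\alpha\,\partial^*_{i\alpha}h,\qquad\Pi h=(\tr h)I .
\end{align*}
These operators do not depend on the choice of basis, and so they preserve equivariance. Left multiplication by $Y_i$ equals $A_i+A_i^*$, which is block tridiagonal in the Hermite expansion. For comparison, the free Jacobi matrix is $A+A^*$ with the backward shift $A$, for which $A^*A=1-e_1e_1^*$. The next lemma shows that the analogous relation nearly holds here. Relations of this kind are familiar at $n=\infty$ from matrix quantum mechanics \cite{HS99}.

\begin{lem}\label{lem:shift}
The operator $\sum_iA_i^*A_i-1+\Pi$ on $\mathcal E_\ell$ has norm at most $2(\ell+1)/n$.
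\end{lem}

\begin{proof}
Let $h\in\mathcal E_\ell$, and let $M$ be a skew-adjoint matrix over $\FF$. Differentiating the identity $h(e^{tM}Ye^{-tM})=e^{tM}h(Y)e^{-tM}$ at $t=0$ gives
\begin{align*}
\sum_{i,\alpha,\gamma}\Tr\big(M[E_\alpha,E_\gamma]\big)\,\partial^*_{i\alpha}\partial_{i\gamma}h=[M,h].
\end{align*}
Here we replaced $\xi_{i\alpha}$ by $\partial_{i\alpha}^*$, using the antisymmetry of the coefficients in $\alpha,\gamma$. Let $e_{jk}$ be the matrix units. For $\beta=2$ the identity extends linearly to all $M$, and we take $M=e_{kj}$. For $\beta=1$ we take $M=e_{kj}-e_{jk}$. Multiplying on the left by $e_{jk}$ and summing over $j,k$, we obtain
\begin{align*}
\sigma^2\sum_{i,\alpha,\gamma}[E_\alpha,E_\gamma]\,\partial^*_{i\alpha}\partial_{i\gamma}h=h-\Pi h+\frac{2-\beta}n(h^\top-h).
\end{align*}
The left side is $\sum_iA_i^*A_ih-\sigma^2Wh$, where $W=\sum_{i,\alpha,\gamma}E_\gamma E_\alpha\partial_{i\alpha}^*\partial_{i\gamma}$.

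Given vectors $v_\alpha\in\CC^n$, put $t_{jkl}=\sum_\alpha(E_\alpha)_{jk}(v_\alpha)_l$. Then
\begin{align*}
\Big|\sum_{\alpha,\gamma}\langle v_\alpha,E_\gamma E_\alpha v_\gamma\rangle\Big|=\Big|\sum_{j,k,l}t_{jkl}\overline{t_{lkj}}\Big|\leq\sum_{j,k,l}|t_{jkl}|^2=\sum_\alpha\|v_\alpha\|^2 .
\end{align*}
We apply this to each column of the matrices $\partial_{i\alpha}h$ and find $|\langle h,Wh\rangle|\leq\EE|\nabla h|^2\leq\ell\|h\|_2^2$. The quadratic form of the operator in the lemma is therefore at most $(\sigma^2\ell+2/n)\|h\|_2^2$ in absolute value. Since the operator is symmetric and preserves $\mathcal E_\ell$, this bounds its norm.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Overview of the proof strategy}

A small isolated group of eigenvalues gives rise to an equivariant function of low rank whose gradient is comparable to its size. Lemma \ref{lem:shift} will show that a function of low rank has little mass in low Hermite degrees. By \eqref{eq:dirichlet} its gradient must then be large, and this conflict yields Theorem \ref{thm:isolated}. Convex ensembles are reduced to the Gaussian case by optimal transport.

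For the large deviations, the density \eqref{eq:density} gives the exact cost of changing finitely many Jacobi coefficients. Convexity shows that all tuples of finite rate are limits of such changes in the Hilbert--Schmidt norm. We then transfer the LDP to the spectrum and the spectral measure.

We use the following standard facts.
\begin{itemize}
\item \emph{Gaussian concentration.} An $L$-Lipschitz function of a standard Gaussian vector exceeds its mean, or its median, by more than $t$ with probability at most $e^{-t^2/2L^2}$.
\item \emph{Hypercontractivity} \cite[Chapter 5]{Jan97}. A real polynomial $f$ of degree at most $\ell$ in Gaussian variables satisfies $(\EE f^4)^{1/2}\leq3^\ell\EE f^2$. By the triangle inequality, $(\EE|h|^4)^{1/2}\leq3^\ell\|h\|_2^2$ for $h\in\mathcal E_\ell$.
\item \emph{Caffarelli's theorem} \cite{Caf00,FGP20}. Suppose a probability measure has density $e^{-W}$ with respect to the standard Gaussian measure, where $W$ is convex with values in $(-\infty,\infty]$. Then the unique gradient of a convex function which transports the Gaussian measure to it is $1$-Lipschitz.
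\item For Hermitian matrices, $\|f(M)-f(M')\|_\HS\leq\operatorname{Lip}(f)\|M-M'\|_\HS$.
\item \emph{Local criterion for an LDP} \cite[Theorems 4.1.11 and 4.1.18, Lemma 1.2.18]{DZ}. Put
\begin{align}\label{eq:local}
\underline I(z)=-\inf_{O\ni z}\limsup_{n\to\infty}\frac{\log\PP(Z_n\in O)}{a_n},\qquad
\overline I(z)=-\inf_{O\ni z}\liminf_{n\to\infty}\frac{\log\PP(Z_n\in O)}{a_n},
\end{align}
with $O$ open. These functions are lower semicontinuous and $0\leq\underline I\leq\overline I$. If they agree and $(Z_n)_n$ is exponentially tight, then the LDP holds with this good rate function. Conversely, the rate function of an LDP equals both.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:isolated} (isolated eigenvalues)}

We compare the numbers of eigenvalues in two nested intervals and then iterate in the manner of De Giorgi. Write $H=H(Y)$ and $B(r)=[x-r,x+r]$, and let $m(r)=\EE\tr\mathbf 1_{B(r)}(H)$.

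\begin{lem}\label{lem:step}
There are absolute constants $C_0$ and $n_0$ such that for $n\geq n_0$, $r>0$ and $n^{-1/12}\leq s\leq1$,
\begin{align*}
m(r)\leq C_0\,s^{-3}\big(m(r+3s)+n^{-1/2}\big)^{1/2}\,m(r+3s).
\end{align*}
\end{lem}

\begin{proof}
For $j=1,2,3$, choose a smooth $f_j:\RR\to[0,1]$ which equals $1$ on $B(r+(j-1)s)$, is supported in $B(r+js)$ and satisfies $|f_j'|\leq2/s$. Set
\begin{align*}
G=f_1(H),\qquad p=f_2(H),\qquad Z=\tr f_3(H),\qquad\varepsilon=m(r+3s)+2n^{-1/2}.
\end{align*}
Then $G,p\in\mathcal E$, $Gp=G$, $0\leq p\leq I$ and $|p|^2\leq Z\leq1$. Moreover, $m(r)\leq\|G\|_2^2$ and $\EE Z\leq m(r+3s)$.

The derivative of $M\mapsto f_j(M)$ at a matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ is a symmetric operator. Its eigenvalues are the $n^2$ divided differences of $f_j$ at the pairs $(\lambda_k,\lambda_l)$. At $M=H$ and for $j=1,2$, at most $2n^2Z$ of them are nonzero, and each is bounded by $2/s$. The map $\xi\mapsto H$ is $\sigma$-Lipschitz. The chain rule thus gives, almost surely,
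\begin{align}\label{eq:grad}
|\nabla G|^2,\ |\nabla p|^2\leq\frac{\sigma^2}n\cdot2n^2Z\cdot\frac4{s^2}\leq\frac{16Z}{s^2}.
\end{align}

As a function of $\xi$, $Z$ is Lipschitz with constant $\sqrt8/(sn)$. Hence
\[
\PP(Z>\EE Z+n^{-1/2})\leq e^{-ns^2/16}\leq e^{-n^{5/6}/16}.
\]
On this event we use $Z\leq1$, the Cauchy--Schwarz inequality and hypercontractivity. For $n$ large, $\ell\leq n^{1/4}$ and $h\in\mathcal E_\ell$, we get
\begin{align}\label{eq:Zh}
\EE\big[Z|h|^2\big]\leq\big(\EE Z+n^{-1/2}+3^\ell e^{-n^{5/6}/32}\big)\|h\|_2^2\leq\varepsilon\|h\|_2^2 .
\end{align}

We now show that functions of low degree cannot concentrate on the range of $p$. This step plays the role of Haagerup's inequality \cite{Haa79}. Let
\begin{align*}
\theta_\ell=\sup\{\langle h,hp\rangle:h\in\mathcal E_\ell,\ \|h\|_2\leq1\}\in[0,1],
\end{align*}
so that $\theta_{-1}=0$. Take $0\leq\ell\leq n^{1/4}$ and $h\in\mathcal E_\ell$ with $\|h\|_2=1$, and put $\rho=2(\ell+1)/n$. Lemma \ref{lem:shift} gives $\sum_i\|A_ih\|_2^2\leq1+\rho\leq2$. It also shows that $h$ is within distance $\rho$ of $\sum_iA_i^*A_ih+\Pi h$. By Gaussian integration by parts and the product rule,
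\begin{align}\label{eq:three}
\langle h,hp\rangle\leq\sum_i\langle A_ih,(A_ih)p\rangle+\sigma\Big|\sum_{i,\alpha}\langle A_ih,E_\alpha h\,\partial_{i\alpha}p\rangle\Big|+|\langle\Pi h,hp\rangle|+\rho .
\end{align}
The first term is at most $(1+\rho)\theta_{\ell-1}$, because $A_ih\in\mathcal E_{\ell-1}$. For the second term, \eqref{eq:casimir} yields the pointwise bound
\[
\sum_\alpha|(A_ih)^*E_\alpha h|^2\leq n|A_ih|^2|h|^2 .
\]
By the Cauchy--Schwarz inequality, \eqref{eq:grad} and \eqref{eq:Zh}, the second term is therefore at most
\begin{align*}
\sigma\sqrt n\;\EE\Big[\Big(\sum_i|A_ih|^2\Big)^{1/2}|h|\,|\nabla p|\Big]\leq2\big(\EE\big[|h|^2|\nabla p|^2\big]\big)^{1/2}\leq\frac{8\sqrt\varepsilon}s .
\end{align*}
The third term is at most $\EE[|h|^2|p|]\leq(\EE[Z|h|^2])^{1/2}\leq\sqrt\varepsilon$. Since $2\rho\leq n^{-1/4}\leq\sqrt\varepsilon$ for large $n$, we conclude from \eqref{eq:three} that
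\begin{align}\label{eq:theta}
\theta_\ell\leq\theta_{\ell-1}+10\sqrt\varepsilon/s .
\end{align}

Now fix $\ell=\lfloor s/(20\sqrt\varepsilon)\rfloor\leq n^{1/4}$. If $\ell=0$, then $20\sqrt\varepsilon/s>1$, and the lemma follows from $m(r)\leq m(r+3s)$. Otherwise $\ell\geq s/(40\sqrt\varepsilon)$, and \eqref{eq:theta} gives $\theta_{\ell-1}\leq1/2$. Let $h$ be the orthogonal projection of $G$ onto $\mathcal E_{\ell-1}$. Using $Gp=G$ and $p^2\leq p$, we get
\begin{align*}
\|h\|_2^2=\langle G,hp\rangle\leq\|G\|_2\langle h,hp\rangle^{1/2}\leq2^{-1/2}\|G\|_2\|h\|_2 .
\end{align*}
So at least half of $\|G\|_2^2$ comes from Hermite degrees $\ell$ and higher. By \eqref{eq:dirichlet} and \eqref{eq:grad},
\begin{align*}
m(r)\leq\|G\|_2^2\leq\frac2\ell\,\EE|\nabla G|^2\leq1280\,s^{-3}\sqrt\varepsilon\;m(r+3s).
\end{align*}
This proves the lemma with $C_0=2000$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isolated}]
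Choose $c_1\in(0,1)$ with $C_0\sqrt{2c_1}\leq2^{-6}$, and define $s_*$ by $c_1s_*^6=n^{-1/2}$. Then $n^{-1/12}\leq s_*\leq1$ for large $n$. Put
\begin{align*}
s_j=\max\{2^{-j}\delta/12,\,s_*\},\qquad r_0=2\delta,\qquad r_{j+1}=r_j-3s_j,\qquad N=\lfloor\delta/(6s_*)\rfloor ,
\end{align*}
so that $r_N\geq\delta$. Assume $m(r_0)\leq c_1(\delta/12)^6$. We claim that $m(r_j)\leq2^{-6j}m(r_0)$ for $j\leq N$. If this holds for some $j<N$, then $m(r_j)+n^{-1/2}\leq2c_1s_j^6$, and Lemma \ref{lem:step} gives $m(r_{j+1})\leq2^{-6}m(r_j)$. This proves the claim. As $m(r_0)\leq2^{-6}$, we obtain
\[
m(\delta)\leq2^{-6(N+1)}\leq2^{-\delta/s_*},
\]
which is the assertion for a small enough $c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strong} (strong convergence)}

We first write the ensemble as a Lipschitz image of $Y$ and collect the usual concentration estimates. We then verify \eqref{eq:tau} for convex matrix models and apply Theorem \ref{thm:isolated}. We often drop the index $n$.

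For $t>0$, let $X^{\wedge t}$ be the tuple obtained by applying $u\mapsto\max(-t,\min(u,t))$ to each $X_i$. For any polynomial $P$, the map $X\mapsto P(X^{\wedge t})$ is equivariant, bounded in operator norm and Lipschitz for $\|\cdot\|_\HS$, with constants independent of $n$. We say that a convergence is \emph{superexponential} if every fixed deviation has probability $O(e^{-Mn})$ for all $M$.

\begin{lem}\label{lem:conc}
Let $(X^{(n)})_n$ be a convex ensemble for which the means $\EE\tr X_i$ are bounded.
\begin{itemize}
\item[(a)] $X$ has the law of $F(Y)$ for an equivariant map $F$ which is $\kappa^{-1/2}$-Lipschitz for $\|\cdot\|_\HS$.
\item[(b)] There are $R,c>0$ such that $\PP(\|X\|>t)\leq e^{-cnt^2}$ for all $t\geq R$.
\item[(c)] For every polynomial $P$, we have $\tr P(X)-\EE\tr P(X)\to0$ superexponentially, and $\langle e_1,P(X)e_1\rangle-\EE\tr P(X)\to0$ in probability.
\end{itemize}
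\end{lem}

\begin{proof}
After scaling, Caffarelli's theorem provides a $\kappa^{-1/2}$-Lipschitz transport map $F$. For $Q\in\mathbb U_n$, the map $Y\mapsto Q^*F(QYQ^*)Q$ is also the gradient of a convex function and transports the same measures. By uniqueness and continuity it equals $F$, which proves (a).

By invariance, $\EE P(X)=(\EE\tr P(X))I$ for every $P$. In particular, for a unit vector $v$, the variable $\langle v,X_iv\rangle$ is a Lipschitz function of $Y$ with bounded mean. Gaussian concentration and a union bound over a $\frac14$-net of the unit sphere with at most $9^{\beta n}$ points give (b).

For $t\geq R$, the Lipschitz constant of $\tr P(X^{\wedge t})$ is $O(n^{-1/2})$. A fixed deviation from its mean thus has probability $O(e^{-c'n^2})$. By (b), this mean is $\EE\tr P(X)+o(1)$, and $X^{\wedge t}\neq X$ with probability at most $e^{-cnt^2}$. Since $t$ is arbitrary, the first part of (c) follows. The second part follows in the same way, with a Lipschitz constant of order one.
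\end{proof}

The next lemma uses the contraction of the Langevin dynamics, as in \cite{GS09,Jek20}. We give the proof because our assumptions differ from those made there.

\begin{lem}\label{lem:moments}
For a convex matrix model, the limits \eqref{eq:tau} exist.
\end{lem}

\begin{proof}
The gradient of $\Tr V$ is a tuple $DV(X)$ of polynomials in $X$, and \eqref{eq:convex} gives
\begin{align}\label{eq:monotone}
\sum_i\tr\big[(X_i-X_i')(D_iV(X)-D_iV(X'))\big]\geq\kappa|X-X'|^2 .
\end{align}
Integration by parts shows that $\sum_i\EE\tr X_iD_iV(X)=\dim(\HH_n^d)/(na_n)\leq2d$. Taking $X'=0$ in \eqref{eq:monotone}, we see that $\EE|X|^2$ is bounded. So Lemma \ref{lem:conc} applies, and all moments are bounded. It remains to show that two limits $\tau,\tau'$ along subsequences $(n)$ and $(n')$ agree.

Write $\hat X=X^{\wedge R}$ and $b(X)=\frac12DV(\hat X)$. For $0<\eta<1$, consider the recursion
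\begin{align}\label{eq:euler}
Z_{k+1}=Z_k-\eta\,b(Z_k)+\sqrt\eta\,Y^{(k)}
\end{align}
with independent Gaussian tuples $Y^{(k)}$. The law \eqref{eq:model} is stationary for the diffusion
\[
dX(t)=dB(t)-\tfrac12DV(X(t))\,dt,
\]
where $B$ is the Brownian motion with $B(1)$ distributed as $Y$. Start the diffusion in this law, and run \eqref{eq:euler} from $Z_0=\hat X(0)$ with the increments of $B$. The map $b$ is Lipschitz for $|\cdot|$ uniformly in $n$. By Lemma \ref{lem:conc}(b), $\EE|b(X(t))-\frac12DV(X(t))|^2\to0$, and $\EE|X(t)-X(s)|^2\leq C|t-s|$ for $|t-s|\leq1$. Gronwall's inequality therefore gives $\limsup_n\EE|Z_k-X(k\eta)|^2\leq C_T\eta$ for $k\eta\leq T$. Along the first subsequence, it follows that
\begin{align}\label{eq:eulerlaw}
\limsup\EE|Z_k-\hat Z_k|^2\leq C_T\eta,\qquad\limsup|\EE\tr P(\hat Z_k)-\tau(P)|\leq C_{T,P}\sqrt\eta .
\end{align}

Gaussian tuples are asymptotically free from any independent, norm bounded tuple whose moments converge in probability to constants \cite[Theorem 5.4.5]{AGZ}. Approximating the truncation by polynomials, we conclude that the limits of the expectations in \eqref{eq:eulerlaw} depend only on the limiting moments of $Z_0$.

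We may thus run \eqref{eq:euler} in dimension $nn'$ from $Z_0=\hat X^{(n)}\otimes I_{n'}$ and from $Z_0'=I_n\otimes\hat X^{(n')}$, with the same Gaussian tuples. Then \eqref{eq:eulerlaw} holds for $(Z_k,\tau)$ and for $(Z_k',\tau')$. Put $u_k=\limsup\EE|Z_k-Z_k'|^2$. We expand the square in \eqref{eq:euler}, use that $b$ is bounded, and apply \eqref{eq:monotone} to $\hat Z_k$ and $\hat Z_k'$. With the first bound in \eqref{eq:eulerlaw}, this yields
\[
u_{k+1}\leq(1-\kappa\eta)u_k+C_T\eta^{3/2}
\]
for small $\eta$. For $\eta=T/N$ we get $u_N\leq Ce^{-\kappa T}+C_T\sqrt\eta$, and hence
\[
|\tau(P)-\tau'(P)|\leq C_Pe^{-\kappa T/2}+C_{T,P}\,\eta^{1/4}.
\]
Letting $N\to\infty$ and then $T\to\infty$ shows that $\tau=\tau'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
The statement on convex matrix models is Lemma \ref{lem:moments}. Under \eqref{eq:tau}, Lemma \ref{lem:conc} applies. The mean empirical eigenvalue measures of $P(X^{\wedge R})$ have uniformly bounded supports, and their moments tend to $\tau(P^k)$. So they converge weakly to a compactly supported measure $\mu_P$. Since $\mu_P$ is determined by its moments, Lemma \ref{lem:conc}(c) shows that
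\begin{align}\label{eq:esd}
\text{the empirical eigenvalue measure of $P(X)$ tends to $\mu_P$ superexponentially.}
\end{align}
Therefore $\sup_{x\in\supp\mu_P}\operatorname{dist}(x,\spec P(X))\to0$ almost surely.

Conversely, after multiplying $P$ by a positive constant, we may apply Theorem \ref{thm:isolated} to $H(Y)=P(F(Y)^{\wedge R})$. Given $x\notin\supp\mu_P$, choose $\delta\leq1$ such that $[x-2\delta,x+2\delta]$ is disjoint from $\supp\mu_P$. The expected number of eigenvalues in this interval is $o(n)$. Hence, for large $n$,
\begin{align*}
\PP\big(\spec P(X)\cap[x-\delta,x+\delta]\neq\emptyset\big)\leq ne^{-c\delta n^{1/12}}+\PP(\|X\|>R),
\end{align*}
which is summable. On the event $\|X\|\leq R$, the spectrum lies in a fixed compact interval. The points of that interval at distance at least $\varepsilon$ from $\supp\mu_P$ are covered by finitely many of the intervals $(x-\delta,x+\delta)$. The Borel--Cantelli lemma now gives the convergence in $d_H$. The statement on norms follows by applying this to $P^*P$.
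\end{proof}

\subsection{Proof of Theorem \ref{thm:LDPJ} (LDP for the coefficients)}

We derive a formula for shifts of finitely many coefficients. It serves both to identify the limit $J^V$ and to compute the functions $\underline I$ and $\overline I$ of \eqref{eq:local} for $Z_n=J^{(n)}$. Exponential tightness holds by Lemma \ref{lem:conc}(b).

Let $\mathcal D$ be the real vector space of self-adjoint tuples $K$ with finitely many nonzero entries, with the zero pattern \eqref{eq:pattern} and with real $c_k(K)$. For $K\in\mathcal D$, define
\begin{align*}
\Delta(J,K)=\Tr\big[V(J+K)-V(J)\big]-2\sum_{k:\,c_k(K)\neq0}\log\frac{c_k(J+K)}{c_k(J)}
\end{align*}
whenever the coefficients in the sum are positive. This is a continuous function of finitely many entries of $J$. Let $\Delta_n$ be the same expression with the $k$-th logarithm multiplied by $(\beta(n-k+1)-1)/(n\beta)$, a factor which tends to $1$. If $\Delta(\cdot,K)$ is defined on the Borel set $\mathcal A\subset\JJ$ and $n$ is large, then \eqref{eq:density} gives
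\begin{align}\label{eq:shift}
\PP(J^{(n)}\in\mathcal A+K)=\EE\Big[\mathbf 1_{\mathcal A}(J^{(n)})\,e^{-a_n\Delta_n(J^{(n)},K)}\Big].
\end{align}

\emph{Small coefficients.} Let the only nonzero entries of $K$ be $c_k(K)=1$ and its transpose. For $\|J\|\leq t$, the trace term in $\Delta$ is bounded by a constant $C_t>0$ independent of $k$, because $K$ has rank two. The left side of \eqref{eq:shift} is at most $1$. So for fixed $k$, $\varepsilon<1$ and large $n$,
\begin{align}\label{eq:smallc}
\PP\big(\|J^{(n)}\|\leq t,\ c_k(J^{(n)})\leq\varepsilon\big)\leq\exp\big(a_n(C_t+\log\varepsilon)\big).
\end{align}
Together with Lemma \ref{lem:conc}(b), this shows that $\underline I(J)=\infty$ if some $c_k(J)$ vanishes.

\emph{The limit.} Apply \eqref{eq:smallc} with $t=R$ and $\varepsilon=\varepsilon_0:=e^{-C_R-1}$, and use Lemma \ref{lem:conc}(c). Every limit in distribution of $(J^{(n)})_n$ is then carried by tuples $J$ with $c_k(J)\geq\varepsilon_0$ for all $k$ and $\langle e_1,P(J)e_1\rangle=\tau(P)$ for all $P$. By Section \ref{sec:jacobi} there is only one such tuple $J^V$. Thus $J^{(n)}\to J^V$ in probability, and $\underline I(J^V)=\overline I(J^V)=0$.

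\emph{A lower bound on the rate.} For $J\in\JJ$, let $K_m(J)\in\mathcal D$ consist of the upper left $m\times m$ corners of $J-J^V$. The function $J\mapsto\|K_m(J)\|_\HS$ is continuous on $\JJ$ and $1$-Lipschitz for $\|\cdot\|_\HS$, and its median under the law of $J^{(n)}$ tends to zero. By Caffarelli's theorem, applied to \eqref{eq:density}, it exceeds this median by $t$ with probability at most $e^{-a_n\kappa t^2/2}$. Letting $m\to\infty$, we obtain
\begin{align}\label{eq:HSbound}
\underline I(J)\geq\frac\kappa2\|J-J^V\|_\HS^2 .
\end{align}

\emph{Identification of the rate.} It remains to treat the set $\JJ_2$ of tuples $J$ with $\|J-J^V\|_\HS<\infty$ and all $c_k(J)>0$. Since $c_k(J^V)\geq\varepsilon_0$, the function $\mathcal I$ in \eqref{eq:rate} is finite on $\JJ_2$ and continuous there for $\|\cdot\|_\HS$. If $J$ and $J+K$ lie in $\JJ_2$ and $K\in\mathcal D$, we can apply \eqref{eq:shift} to small neighborhoods of $J$. This gives
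\begin{align}\label{eq:cocycle}
\underline I(J+K)=\underline I(J)+\Delta(J,K),\qquad\overline I(J+K)=\overline I(J)+\Delta(J,K).
\end{align}
In particular, $\Delta(J^V,tK)\geq0$ for all small $t$ of either sign. The difference $\Delta(J^V,K)-\mathcal I(J^V+K)$ is linear in $K$, and $\mathcal I(J^V+tK)=O(t^2)$. So this difference vanishes. Consequently,
\begin{align}\label{eq:cocycleI}
\mathcal I(J+K)=\mathcal I(J)+\Delta(J,K)
\end{align}
whenever $J,J+K\in\JJ_2$ and $K\in\mathcal D$. This holds first for $J\in J^V+\mathcal D$, and then in general by continuity.

Let $J\in\JJ_2$ and $K_m=K_m(J)$. The tuples $J^V+K_m$ and $J-K_m$ belong to $\JJ_2$, and they converge in $\|\cdot\|_\HS$ to $J$ and to $J^V$, respectively. From \eqref{eq:cocycle}, \eqref{eq:cocycleI} and lower semicontinuity,
\begin{align*}
\overline I(J)\leq\liminf_{m\to\infty}\overline I(J^V+K_m)=\lim_{m\to\infty}\mathcal I(J^V+K_m)=\mathcal I(J).
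\end{align*}
On the other hand, $\underline I(J-K_m)\geq0$ implies
\begin{align*}
\underline I(J)\geq\Delta(J-K_m,K_m)=\mathcal I(J)-\mathcal I(J-K_m)\xrightarrow[m\to\infty]{}\mathcal I(J).
\end{align*}
Hence $\underline I=\overline I=\mathcal I$ on $\JJ$. Together with \eqref{eq:HSbound}, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:LDPS} (LDP for the spectrum)}

The contraction principle does not apply, since the first coefficients do not see an eigenvalue with a very small spectral weight. For the upper bound, we give the eigenvalues visible weights at an arbitrarily small cost. A similar device is used in \cite{Aus25}. For the lower bound, we shift a typical tuple and use Theorem \ref{thm:strong} to exclude further eigenvalues.

Conjugation by an independent Haar matrix does not change the law of $X^{(n)}$. We may therefore write
\[
\mu_n=\mu_{P,J^{(n)}}=\sum_{l=1}^nw_l\delta_{\lambda_l},
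\]
where the $\lambda_l$ are the eigenvalues of $P(X^{(n)})$. The weights are Dirichlet distributed with all parameters $\beta/2$, and they are independent of $(\lambda_1,\dots,\lambda_n,\|X^{(n)}\|)$. We need a standard estimate for them.

\begin{lem}\label{lem:weights}
Split the weights into $m$ groups of sizes $n_j\geq0$ with $n_j/n\to p_j$, and let $W^{(n)}$ be the vector of the group sums. Then $W^{(n)}$ satisfies the large deviation upper bound on the simplex with speed $a_n$ and rate
\[
D(y)=\sum_{j:\,p_j>0}p_j\log(p_j/y_j).
\]
If $n_j\geq1$ whenever $y_j>0$, then $\liminf a_n^{-1}\log\PP(W^{(n)}\in O)\geq-D(y)$ for each neighborhood $O$ of $y$.
\end{lem}

\begin{proof}
Passing to subsequences and deleting empty groups, we may assume that all $n_j\geq1$. Then $W^{(n)}$ has the law of $(z_j/\sum_lz_l)_j$ with independent $n\beta z_j\sim\chi^2_{\beta n_j}$. Stirling's formula in the $\chi^2$-density shows that $z_j$ satisfies an LDP on $[0,\infty)$. The good rate function is $p_jg(z/p_j)$ if $p_j>0$, and $z$ if $p_j=0$. The normalization is continuous except at the origin, where the joint rate is infinite. The contraction principle then gives the rate $\inf_{t>0}(g(t)+D(y))=D(y)$.
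\end{proof}

Let $\mu$ be a compactly supported probability measure. Call a partition of $\RR$ into intervals $B_1,\dots,B_m$ \emph{admissible} if no endpoint is an atom of $\mu$ or $\mu_P$. Let $n_j$ be the number of eigenvalues in $B_j$. By \eqref{eq:esd}, there are $\eta_n\to0$ such that
\[
\max_j|n_j/n-\mu_P(B_j)|\leq\eta_n
\]
outside an event of superexponentially small probability. Lemma \ref{lem:weights} holds for every sequence of group sizes. So it applies to $(\mu_n(B_j))_j$ conditionally on the eigenvalues, uniformly outside this event. We also recall that
\begin{align}\label{eq:entropy}
\mathcal K(\mu_P|\mu)=\sup\sum_j\mu_P(B_j)\log\frac{\mu_P(B_j)}{\mu(B_j)},
\end{align}
where the supremum is over admissible partitions.

Take $\mu=\mu_{P,J}$, and compare the upper bound of Lemma \ref{lem:weights} with the lower bound of Theorem \ref{thm:LDPJ} near $J$. This gives $\mathcal K(\mu_P|\mu_{P,J})\leq\mathcal I(J)$. In particular,
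\begin{align}\label{eq:bulk}
\supp\mu_P\subset\spec P(J)\qquad\text{if }\mathcal I(J)<\infty .
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:LDPS}]
Exponential tightness follows from Lemma \ref{lem:conc}(b). Let $\underline I$ and $\overline I$ now be the functions \eqref{eq:local} for $Z_n=S_n$.

\emph{Upper bound.} We show that $\mathcal F(S)\leq\underline I(S)$, and we may assume $\underline I(S)<\infty$. Choose $t$ with $\PP(\|X^{(n)}\|>t)\leq e^{-a_n(\underline I(S)+1)}$. Fix $\varepsilon\in(0,1)$ and distinct points $x_1,x_2,\dots$ which are dense in $S$. If $S$ is finite, the sequence terminates and we only use the existing indices. For $m\geq1$, choose $\delta_m\leq1/m$ such that the intervals $[x_j-\delta_m,x_j+\delta_m]$, $j\leq m$, are disjoint. Let $\mathcal A_m$ be the set of Jacobi tuples $J$ of finite size at least $m$ with
\begin{align*}
\|J\|\leq t,\qquad d_H(\spec P(J),S)\leq\delta_m,\qquad\mu_{P,J}([x_j-\delta_m,x_j+\delta_m])\geq\varepsilon2^{-j}\quad\text{for }j\leq m.
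\end{align*}
If $d_H(S_n,S)\leq\delta_m$, each of these intervals contains an eigenvalue. We select one from each and apply Lemma \ref{lem:weights} with the selected weights as groups of size one. The remaining weights form one more group, to which we assign the mass $1-\varepsilon$. This gives
\begin{align*}
\limsup_{n\to\infty}\frac1{a_n}\log\PP(J^{(n)}\in\mathcal A_m)\geq-\underline I(S)+\log(1-\varepsilon).
\end{align*}
By Theorem \ref{thm:LDPJ}, the closure of $\mathcal A_m$ contains a tuple with rate at most $\underline I(S)-\log(1-\varepsilon)$. Let $J$ be a limit point of these tuples as $m\to\infty$. It obeys the same bound, and it is a limit of elements of $\mathcal A_m$ along a subsequence. Thus $\spec P(J)\subset S$ by \eqref{eq:semicont}. The weak convergence of the spectral measures gives $\mu_{P,J}(\{x_j\})\geq\varepsilon2^{-j}$ for every $j$, so that $\spec P(J)=S$. We conclude by letting $\varepsilon\to0$.

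\emph{Lower bound.} We show that $\overline I(\spec P(J))\leq\mathcal I(J)$ for $J\in\JJ_2$. The tuples $J^V+K_m(J)$ converge to $J$ in norm, and their rates converge to $\mathcal I(J)$. By lower semicontinuity, it suffices to treat $J=J^V+K$ with $K\in\mathcal D$.

Fix a metric on $\JJ$. Let $\mathcal G_n$ be the set of Jacobi tuples $J'$ of size $n$ within distance $\eta_n$ of $J^V$ such that $\|J'\|\leq R$ and $d_H(\spec P(J'),\supp\mu_P)\leq\eta_n$. By Theorems \ref{thm:strong} and \ref{thm:LDPJ}, we have $\PP(J^{(n)}\in\mathcal G_n)\to1$ if $\eta_n\to0$ slowly enough. Then \eqref{eq:shift} and \eqref{eq:cocycleI} give
\begin{align*}
\PP(J^{(n)}\in\mathcal G_n+K)=\exp\big(-a_n(\mathcal I(J)+o(1))\big).
\end{align*}
It remains to prove that $\spec P(J_n'+K)\to\spec P(J)$ for every choice of $J_n'\in\mathcal G_n$. In view of \eqref{eq:semicont}, we only need to show that any limit $\lambda$ of eigenvalues of $P(J_n'+K)$ along a subsequence lies in $\spec P(J)$.

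Let $v_n$ be corresponding unit eigenvectors. We may assume that they converge weakly in $\ell^2$ to some $v$, and then $P(J)v=\lambda v$. If $v\neq0$, we are done. Suppose $v=0$. The matrices $P(J_n'+K)-P(J_n')$ are bounded and supported in a fixed finite corner, so $\|(P(J_n')-\lambda)v_n\|\to0$. By the definition of $\mathcal G_n$, this means $\lambda\in\supp\mu_P$. Then $\lambda\in\spec P(J)$ by \eqref{eq:bulk}.

We have shown that $\underline I=\overline I=\mathcal F$, which is the LDP. Theorem \ref{thm:strong} implies $\mathcal F(\supp\mu_P)=0$. By \eqref{eq:HSbound}, any zero of $\mathcal F$ equals $\spec P(J^V)$, so the zero is unique. The last assertion of the theorem is \eqref{eq:bulk}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sumrule} (sum rule)}

The map $J\mapsto\mu_{P,J}$ is continuous. The contraction principle therefore gives the LDP with the left side of \eqref{eq:sumrule} as good rate function. We denote it by $\mathcal L(\mu)$ and compute it a second time from \eqref{eq:local}, by conditioning on the eigenvalues.

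Fix an admissible partition and $\varepsilon>0$. If $\mu_n$ lies in a small enough neighborhood of $\mu$, then $|\mu_n(B_j)-\mu(B_j)|\leq\varepsilon$ for all $j$, and $S_n$ belongs to the closed set
\[
\mathcal C_\varepsilon=\{S:\operatorname{dist}(x,S)\leq\varepsilon\text{ for all }x\in\supp\mu\}.
\]
Theorem \ref{thm:LDPS} and Lemma \ref{lem:weights} with $p_j=\mu_P(B_j)$ yield
\begin{align*}
\mathcal L(\mu)\geq\inf_{\mathcal C_\varepsilon}\mathcal F+\inf\big\{D(y):|y_j-\mu(B_j)|\leq\varepsilon\text{ for all }j\big\}.
\end{align*}
We let $\varepsilon\to0$, using that both rate functions are good, and take the supremum in \eqref{eq:entropy}. This shows that $\mathcal L(\mu)$ is at least the right side of \eqref{eq:sumrule}.

Conversely, let $O$ be a neighborhood of $\mu$, and let $S\supset\supp\mu$ be compact. Choose an admissible partition and $\varepsilon>0$ such that $O$ contains every measure whose masses on the $B_j$ are within $\varepsilon$ of those of $\mu$. If $\mu(B_j)>0$, then the interior of $B_j$ meets $S$. Hence $n_j\geq1$ for all such $j$ once $d_H(S_n,S)$ is small. The lower bounds in Theorem \ref{thm:LDPS} and Lemma \ref{lem:weights}, together with \eqref{eq:entropy}, give
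\begin{align*}
\liminf_{n\to\infty}\frac1{a_n}\log\PP(\mu_n\in O)\geq-\mathcal F(S)-\mathcal K(\mu_P|\mu).
\end{align*}
Since $O$ and $S$ were arbitrary, \eqref{eq:sumrule} follows. \qed

\end{document}
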